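\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1.3in]{geometry}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\wP}{\widehat{\mathbb{P}}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\frakm}{\mathfrak{m}}
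\newcommand{\CAlg}{\mathcal{C}\mathrm{Alg}}
\newcommand{\Perf}{\mathcal{P}\mathrm{erf}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fib}{\operatorname{Fib}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\gl}{\operatorname{gl}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\cotimes}{\mathbin{\widehat{\otimes}}}
\newcommand{\tqed}{\leavevmode\unskip\nobreak\hfill\quad\hbox{$\triangleleft$}}

\begin{document}

\title{Mandell's theorem at finite height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a Lubin--Tate spectrum of height $h$ over an algebraically closed field. We prove that for every finite complex $X$, the space of $\bbE_\infty$ $E$-algebra maps $E^X\rightarrow E$ has the same $h$-type as the $p$-completion of $X$. In particular, $E$-cochains are fully faithful on the $p$-adic homotopy category of finite nilpotent complexes of dimension at most $h$. The comparison of $h$-types is sharp at every height and prime: there can be infinitely many $\bbE_\infty$ maps $E^X\rightarrow E^{S^{h+1}}$ which come from no map of spaces.
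\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an $\bbE_\infty$ ring spectrum. Then every space $X$ has an $\bbE_\infty$ $A$-algebra $A^X$ of cochains, and evaluation at points defines a map
\[
X\rightarrow\CAlg_A(A^X,A).
\]
Maps of algebras $A^X\rightarrow A^Y$ are the same as maps from $Y$ to the right side, so this map measures whether every map of cochain algebras has a geometric origin. When $A=\overline{\bbF}_p$ and $X$ is nilpotent of finite type, Mandell \cite{Man} proved that it is a $p$-completion; see \cite{BB} for a version without finiteness hypotheses and \cite{BS} for a recent treatment.

This paper concerns the case where $A$ is a Lubin--Tate spectrum $E$ of finite height $h\geq 1$, with algebraically closed residue field $\kappa$ of characteristic $p$. The literal analogue of Mandell's theorem fails, as $K(\bbZ/p,h+1)$ has the cochains of a point. What is known is that the above map is an equivalence when $X$ is $h$-truncated with finitely many components and its homotopy groups are finite $p$-groups. Hopkins and Lurie \cite[Section 5.4]{HL} reduced this to their Conjecture 5.4.14, of which they later announced a proof, and it was established by Burklund--Schlank--Yuan \cite{BSY} using the chromatic Nullstellensatz. The only connected finite complexes to which this applies are contractible. Our main theorem covers all finite complexes.

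\begin{theorem*}[Theorem \ref{thm:main}]
Let $X$ be a finite complex. Then there is a natural equivalence
\[
\tau_{\leq h}\CAlg_E(E^X,E)\simeq\tau_{\leq h}X_p^\wedge.
\]
Thus for every complex $Y$ of dimension at most $h$,
\[
\pi_0\CAlg_E(E^X,E^Y)\cong[Y,X_p^\wedge].
\]
In particular, $X\mapsto E^X$ embeds the homotopy category of $p$-completed finite nilpotent complexes of dimension at most $h$ fully faithfully into the opposite of the homotopy category of $\bbE_\infty$ algebras over $E$.
\tqed
\end{theorem*}

The first two assertions place no condition on the dimension or fundamental group of $X$. They hold more generally for finite colimits of $\pi$-finite spaces, such as classifying spaces of finite groups. The range cannot be improved.

\begin{theorem*}[Theorem \ref{thm:sharp}]
At every height and prime, there is an $h$-connected finite complex $X$ such that $\pi_{h+1}X\cong\bbZ/p$, whereas $\pi_{h+1}\CAlg_E(E^X,E)$ surjects onto the additive group of $\kappa$.
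\tqed
\end{theorem*}

\subsection{Preliminaries}

Mandell's theorem is proved by induction up a Postnikov tower. This is not available at finite height. For $n>h+1$, the $p$-finite spaces approximating $S^n$ are all $K(h)$-acyclic, and so see nothing of the algebra $E^{S^n}$. Nor is there a connectivity argument, since $E$ is periodic. Already for spheres, the theorem is a vanishing statement which has to be proved by other means.

One might try the obstruction theory of Balderrama \cite[Section 6.5]{Bal}, which computes spaces of $\bbE_\infty$ maps from the Quillen cohomology of rings with power operations, and which was our starting point. At height $1$ and for $X=S^{2m+1}$ with $m\geq 1$, it identifies $\pi_{2n+1}$ and $\pi_{2n}$ of $\CAlg_E(E^X,E)$ with the kernel and cokernel of $p^n\sigma-p^m$ on $W(\kappa)$, where $\sigma$ is the Frobenius. So $\pi_0$ and $\pi_1$ are trivial and $\pi_2\cong\kappa$. See \cite{vN} for presentations of cochain algebras at height $1$, and \cite{BR} for the role of these algebras in unstable periodic homotopy theory. For a general complex at a general height, the obstruction groups are not known. We do not compute them. We use only a feature visible in this example: they vary algebraically with the residue field.

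Throughout, an \emph{$E$-algebra} is a $K(h)$-local $\bbE_\infty$ algebra over $E$. These form an $\infty$-category $\CAlg_E^\loc$, with tensor product $\cotimes$ and free functor $\wP$, whose homogeneous parts are the $K(h)$-local extended powers $\wP_w$. An undecorated $\otimes$ is not completed. We write $\frakm\subset E_0$ for the maximal ideal, $\bbT$ for Rezk's monad of power operations, and $X_p^\wedge$ for the Bousfield--Kan completion.

\subsection{Machinery}

The proof has two general ingredients.

\subsubsection{Lubin--Tate points}(Section \ref{sec:points}).
Every perfect $\kappa$-algebra $R$ has a Lubin--Tate spectrum $E(R)$, so an $E$-algebra $A$ determines a sheaf $\calF_A(R)=\CAlg_E(A,E(R))$. Its homotopy sheaves are perfect unipotent group schemes. The argument is modeled on To\"en's theory of affine stacks \cite{Toe}. The main difficulty in our theorem is to exclude copies of the additive group from $\pi_i\calF_{E^X}$ for $i\leq h$.

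\subsubsection{Strict roots of unity}(Section \ref{sec:roots}).
We need to know that $\Map(\bbZ/p,\gl_1A)$ depends only on $\calF_A$. For this we run the small object argument of \cite{BSY}, checking that each step satisfies descent. The hard step is killing a class of odd degree. It is handled with $\bbE_m$ algebras for finite $m$, using Burklund's idea \cite{Bur} of playing Adams filtration against the dimension of the $\bbE_m$ operad, together with a sublinear vanishing curve of the kind familiar from the nilpotence theorem \cite{DHS}.

\subsection{Applications}

Section \ref{sec:cochains} applies this to cochains. The fibers of $X\rightarrow\calF_{E^X}$ turn out to have no reduced mod $p$ cohomology through degree $h$. On the other hand, in characteristic $p$ the additive group is detected by mod $p$ cohomology, through its Artin--Schreier covers, as in Serre's theory of proalgebraic groups \cite{Ser}. Combining these facts proves the main theorem.

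\section{Lubin--Tate points}\label{sec:points}

This section attaches to each $E$-algebra a sheaf on perfect $\kappa$-algebras, and describes its homotopy sheaves.

\subsection{Review}

Write $\Perf_\kappa$ for the category of perfect $\kappa$-algebras. A space is \emph{$p$-finite} if it is $\pi$-finite and its homotopy groups are $p$-groups. We gather the main external inputs into one statement.

\begin{theorem}\label{thm:inputs}
\hphantom{blank}
\begin{enumerate}
\item There is a fully faithful functor $E(-)\colon\Perf_\kappa\rightarrow\CAlg_E^\loc$ with
\[
\pi_\ast E(R)\cong W(R)[[u_1,\ldots,u_{h-1}]][u^{\pm1}].
\]
It has a right adjoint, sending $A$ to the limit $A^\flat$ of $\pi_0A/\frakm$ along Frobenius. Its essential image consists of the algebras whose derived reduction mod $\frakm$ is even with perfect $\pi_0$ \cite[Theorem 2.38]{BSY}.
\item For a $\bbT$-ring $S$, reduction mod $\frakm$ identifies $\bbT$-ring maps $S\rightarrow\pi_0E(R)$ with $\kappa$-algebra maps $S/\frakm\rightarrow R$ \cite[Theorem 3.4]{BSY}.
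\item Every nonzero $E$-algebra maps to $E(R)$ for some $R\neq0$ \cite[Theorem 5.1]{BSY}.
\item The $E$-modules $\wP_w(E)$ and $\wP_w(\Sigma E)$ are finitely generated and free. The ring $\bigoplus_w\pi_\ast\wP_w(E)$ is the free $\bbT$-ring on a class in degree $0$, and is polynomial on even classes. The ring $\bigoplus_w\pi_\ast\wP_w(\Sigma E)$ is exterior on odd classes \cite{Rez1,Rez2}; see \cite[Theorem 6.3.1]{Bal}.
\item Limits of $K(h)$-local spectra over a $\pi$-finite space commute with colimits \cite[Theorem 5.2.1]{HL}.
\item There is an equivalence of $E$-algebras $E[\bbZ/p]\simeq E^{K(\bbZ/p,h)}$ \cite[Corollary 5.3.26]{HL}.
\item If $B$ is connected, $p$-finite, and $h$-truncated, then $E\cotimes_{E^B}E\simeq E^{\Omega B}$ and $B\simeq\CAlg_E(E^B,E)$ \cite[Section 5.4]{HL}, \cite[Proposition 8.14]{BSY}; see also \cite{BCSY}.
\qed
\end{enumerate}
\end{theorem}

\subsection{Unipotent sheaves}\label{ssec:unipotent}

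By a \emph{sheaf} we mean an fpqc sheaf of spaces on $\Perf_\kappa^{\mathrm{op}}$. To avoid issues of size, we tacitly bound all rings and homotopy rings by a strong limit cardinal larger than $|\kappa|$ and of cofinality larger than $\aleph_1$. Spaces are regarded as constant sheaves. Write $\calO$ for the sheaf $R\mapsto R$, which has no higher cohomology on affines, $\varphi$ for its Frobenius, and $\bbA^1=\Spec\kappa[t^{1/p^\infty}]$.

A \emph{unipotent group} is a sheaf of groups represented by a perfect unipotent affine group scheme over $\kappa$, with no finiteness condition. We use the following standard facts \cite{Wat}. Unipotent groups are closed among sheaves of groups under kernels, images, quotients by normal unipotent subgroups, extensions, and countable limits. A nontrivial unipotent group has a nonzero homomorphism to $\calO$. Every torsor under an affine group scheme over $\kappa$ has a $\kappa$-point \cite[Theorem 1.1]{Wib}. Hence $U\mapsto U(\kappa)$ is exact on unipotent groups. As these are reduced, it follows that $U(\kappa)$ is dense in $U$, so this functor is also conservative.

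Call a map of presheaves a \emph{local equivalence} if its sheafification is $\infty$-connective.

\begin{lemma}\label{lem:local}
Among presheaves which preserve finite products of rings, local equivalences are closed under countable products and sequential limits.
\end{lemma}
\begin{proof}
A map of such presheaves is a local equivalence precisely when every lifting problem against $S^{n-1}\rightarrow\ast$, for $n\geq0$, which is posed over $R$ can be solved over some faithfully flat perfect $R$-algebra. Countably many problems can be solved at once over the tensor product of these algebras. This handles products, and a sequential limit is an equalizer of two maps between countable products.
\end{proof}

\begin{defn}
A pointed sheaf $\calY$ is \emph{unipotent} if for each $i\geq1$, the sheaf $\pi_i\calY$ is a unipotent group and $\pi_i(\calY(\kappa))\rightarrow(\pi_i\calY)(\kappa)$ is an isomorphism. For any pointed sheaf $\calY$, write $\calY^\circ\subset\calY$ for the image of the basepoint.
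\tqed
\end{defn}

\begin{lemma}\label{lem:closure}
Unipotent sheaves are closed under fibers and sequential limits. For a tower of unipotent sheaves, $\pi_i\lim_n\calY_n\cong\lim_n\pi_i\calY_n$ for $i\geq1$.
\end{lemma}
\begin{proof}
For fibers, use the long exact sequence and the five lemma. Lemma \ref{lem:local}, applied to the maps from homotopy presheaves to homotopy sheaves, shows that the latter commute with countable products. So there are exact sequences
\[
\prod_n\pi_{i+1}\calY_n\xrightarrow{1-\mathrm{shift}}\prod_n\pi_{i+1}\calY_n\rightarrow\pi_i\lim_n\calY_n\rightarrow\lim_n\pi_i\calY_n\rightarrow1.
\]
The image of the first map is a closed subgroup which surjects onto every finite subproduct. Thus the first map is surjective, both on sheaves and on $\kappa$-points. Comparing with the Milnor sequence of the tower $\calY_n(\kappa)$ finishes the proof.
\end{proof}

\subsection{The sheaf of points}

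For $A\in\CAlg_E^\loc$, define
\[
\calF_A(R)=\CAlg_E(A,E(R)).
\]
This is a sheaf, by flat descent for the homotopy groups in Theorem \ref{thm:inputs}(1). The functor $A\mapsto\calF_A$ sends colimits to limits, and $\calF_{E(R)}=\Spec R$.

\begin{prop}\label{prop:unipotent}
Fix an $E$-algebra $A$ and maps $x,y\colon A\rightarrow E$.
\begin{enumerate}
\item The sheaf $\calF_A$, pointed by $x$, is unipotent.
\item If $E\cotimes_{x,A,y}E\neq0$, then $x$ and $y$ are homotopic.
\end{enumerate}
\end{prop}
\begin{proof}
Set $A_0=E$. Given $A_n\rightarrow A$, choose a map from a free $E$-module $M_n$ to $\Fib(A_n\rightarrow A)$ which is surjective on homotopy groups, and set $A_{n+1}=A_n\cotimes_{\wP M_n}E$. This maps to $A$, and the maps between the successive fibers are zero on homotopy groups, so $A\simeq\colim_nA_n$. Writing $\calF_n=\calF_{A_n}$ and $\calY_n=\calF_{\wP M_n}$, we obtain $\calF_A\simeq\lim_n\calF_n$ and fiber sequences
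\[
\calF_{n+1}\rightarrow\calF_n\rightarrow\calY_n.
\]

(1)~~Each $\pi_i(\calY_n(R))$ is naturally a product of copies of $W(R)$. So $\calY_n$ is unipotent, and Lemma \ref{lem:closure} applies.

(2)~~By Theorem \ref{thm:inputs}(3), $x$ and $y$ become homotopic in $\calF_A(R)$ for some $R\neq0$. We first show inductively that they are homotopic in $\calF_n(\kappa)$. If this holds for $n$, then in $\pi_0(\calF_{n+1}(\kappa))$ they differ by the action of some $\alpha\in\pi_1(\calY_n(\kappa))$. Over $R$, the element $\alpha$ lies in the image of $\pi_1\calF_n$. As $\kappa\rightarrow R$ is faithfully flat, $\alpha$ is a $\kappa$-point of this image, so it lifts to $\pi_1(\calF_n(\kappa))$. This gives the claim for $n+1$.

The sheaves of homotopy classes of paths from $x$ to $y$ in $\calF_n$ thus form a tower of trivial $\pi_1\calF_n$-torsors, whose $\kappa$-points are the homotopy classes of paths in $\calF_n(\kappa)$. The limit of this tower has an $R$-point, so is a torsor under $\lim_n\pi_1\calF_n$, so has a $\kappa$-point. This compatible system of path classes lifts to a path in $\calF_A(\kappa)$.
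\end{proof}

\subsection{Profinite spaces}

\begin{lemma}\label{lem:pfinite}
If $B$ is pointed, connected, $p$-finite, and $h$-truncated, then $B\rightarrow\calF_{E^B}^\circ$ is an equivalence of sheaves.
\end{lemma}
\begin{proof}
Iterating the first part of Theorem \ref{thm:inputs}(7) shows that $\Omega^{h+1}\calF_{E^B}$ is contractible. So both sides are connected and $h$-truncated. By the second part and Proposition \ref{prop:unipotent}, the induced maps on homotopy sheaves are maps of unipotent groups which are bijective on $\kappa$-points.
\end{proof}

\begin{lemma}\label{lem:continuity}
Let $\{B_n\}$ be a tower of spaces as in Lemma \ref{lem:pfinite}, and let $\calB$ be its limit in sheaves. Then $\calB$ is connected and unipotent, and $H^\ast(\calB;\calO)\cong\colim_nH^\ast(B_n;\kappa)$.
\end{lemma}
\begin{proof}
Unipotence follows from Lemmas \ref{lem:closure} and \ref{lem:pfinite}. Using minimal fibrations, model the tower by Kan fibrations between levelwise finite Kan complexes $S_n$. The presheaf sending $R$ to the Kan complex of locally constant maps $\Spec R\rightarrow S_n$ has sheafification $B_n$, and these presheaves form a tower of Kan fibrations. By Lemma \ref{lem:local}, the geometric realization of the simplicial affine scheme $\Spec(\colim_n\kappa^{S_n})$ maps to $\calB$ by a local equivalence. This gives the formula for cohomology. Moreover, the homotopy groups of each presheaf in the tower consist of locally constant maps to the finite groups $\pi_iB_n$. So the tower is objectwise connected with Mittag-Leffler $\pi_1$, and its limit is connected.
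\end{proof}

\section{Strict roots of unity}\label{sec:roots}

For an $E$-algebra $A$, write
\[
\mu(A)=\Map(\bbZ/p,\gl_1A)\simeq\CAlg_E(E[\bbZ/p],A).
\]
In this section we show that $\mu(A)$ can be recovered from $\calF_A$. For related descent statements, over profinite sets, see \cite[Section 6]{Kei}.

Amitsur complexes will be treated as semicosimplicial objects, so that the Amitsur complex of an $\bbE_m$ algebra is a diagram of $\bbE_m$ algebras. We repeatedly use that totalizations of uniformly truncated spaces commute with filtered colimits.

\subsection{Extension to \texorpdfstring{$\bbE_m$}{Em} algebras}

\begin{lemma}\label{lem:extension}
There are an integer $m\geq 2$ and a functor $\calG$, from $\bbE_m$ algebras in $E$-modules to $m$-truncated spaces, such that:
\begin{enumerate}
\item $\calG$ preserves limits and filtered colimits;
\item $\calG(D)\simeq\mu(L_{K(h)}D)$, naturally in $\bbE_\infty$ algebras $D$.
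\end{enumerate}
In particular, $\mu$ is truncated, and preserves limits and filtered colimits of $E$-algebras.
\end{lemma}
\begin{proof}
By the periodicity theorem \cite{HS}, every homotopy class in a finite $p$-local spectrum of type at least $h+1$ extends over a generalized Moore spectrum of type $h+1$. Starting from such a Moore spectrum and coning off finitely many maps of this kind, we obtain a finite connective $E$-acyclic spectrum $V$ with $\pi_0V=\bbZ/p$ and $\pi_iV=0$ for $1\leq i\leq h$. The fiber $N$ of $V\rightarrow\bbZ/p$ is $(h+1)$-connective and $E$-acyclic. For an $E$-algebra $A$, the fiber of $\gl_1A\rightarrow L_E\gl_1A$ has no homotopy above degree $h$ \cite[Theorem 4.11]{AHR}. Hence $\Map(N,\gl_1A)\simeq\ast$, and $\mu(A)\simeq\Map(V,\gl_1A)$.

For $m$ large, $\Sigma^mV\simeq\Sigma^\infty T$, where $T$ is an $(m-1)$-connected finite complex which is a suspension. Define
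\[
G(D)=\Map_\ast(T,B^m\GL_1D)\simeq\Map_{\bbE_m}(\Omega^mT,\GL_1D).
\]
This preserves limits and filtered colimits, and agrees with $\mu$ on $E$-algebras. The space $G(D)$ is a loop space with $\Omega^{m+1}G(D)\simeq\Map(\Sigma^{m+1}V,D)\simeq\ast$, and so is $m$-truncated.

Set $\calG(D)=G(L_{K(h)}D)$. On $E$-modules $L_{K(h)}$ is $\frakm$-completion, so $\calG$ preserves limits. By \cite{Bur}, there is a finite spectrum $M$ of type $h$ which is an $\bbE_m$ ring. Then $L_{K(h)}D\simeq\Tot(D\otimes M^{\otimes\bullet+1})$, and thus
\[
\calG(D)\simeq\Tot G(D\otimes M^{\otimes\bullet+1}).
\]
The right side preserves filtered colimits.
\end{proof}

Fix $m$ and $\calG$ for the rest of this section.

\subsection{A vanishing curve}

Let $P=\bigoplus_{w\geq0}\wP_w(\Sigma E)$, the sum not being completed. This is an $\bbE_\infty$ algebra in graded $E$-modules, and we call $w$ the \emph{weight}. By Theorem \ref{thm:inputs}(4), $\Lambda=\pi_\ast P$ is exterior on odd classes. These may be taken to be homogeneous, with finitely many of each weight. Let $a(w)$ be the largest number of distinct generators whose weights sum to at most $w$. If $r_c$ generators have weight at most $c$, then $a(w)\leq r_c+w/c$. Thus $a$ is nondecreasing and
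\begin{equation}\label{eq:sublinear}
\lim_{w\rightarrow\infty}a(w)/w=0.
\end{equation}

Let $C^\bullet=E^{\otimes_P\bullet+1}$ be the Amitsur complex of the augmentation $P\rightarrow E$, and write $H=E\otimes_PE$ and $I=\Fib(P\rightarrow E)$.

\begin{lemma}\label{lem:curve}
Each $H_w$ is a finitely generated free $E$-module, and the cosimplicial group $\pi_\ast C^\bullet_w$ has no cohomology above degree $a(w)$.
\end{lemma}
\begin{proof}
The Whitehead filtrations of $P$ and $E$ give K\"unneth spectral sequences for $\pi_\ast C^n$, natural in the cosimplicial variable. Their initial terms form the cobar complex of $\Gamma=\Tor^\Lambda(E_\ast,E_\ast)$, a divided power coalgebra on classes of even total degree. So they collapse, giving finite filtrations in each weight. The first claim is the case $n=1$. The cobar complex of $\Gamma$ has exterior cohomology, with one generator in cohomological degree $1$ for each generator of $\Lambda$, of the same weight. This gives the second claim.
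\end{proof}

For a $P$-module $N$ in nonnegative weights, define a filtered graded spectrum $\nu N$ by
\[
(\nu N)^k=\Tot\tau_{\geq k}(N\otimes_PC^\bullet),\qquad k\in\bbZ.
\]
The functor $\nu$ is lax symmetric monoidal, so $\nu N$ is a module over the $\bbE_\infty$ algebra $\nu P$. Define the \emph{realization} of a filtered graded spectrum by taking the colimit as $k\rightarrow-\infty$ and summing over weights. In each weight, $\nu N$ realizes to $\Tot(N\otimes_PC^\bullet)$. This is $N$, since $I^{\otimes_Pn}$ is concentrated in weights at least $n$. So realization is a symmetric monoidal colimit-preserving functor from $\nu P$-modules to $P$-modules, and sends $\nu N$ to $N$.

A \emph{cell of filtration $s$ and weight $w$} is a free $\nu P$-module corepresenting $L\mapsto\pi_tL^{t+s}_w$ for some $t$. Filtrations and weights add under tensor products, and suspension lowers filtration by $1$.

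\begin{lemma}\label{lem:cells}
\hphantom{blank}
\begin{enumerate}
\item If $L$ is a cell of filtration $s$ and weight $w$ with $s>a(w)$, then every map $L\rightarrow\nu P$ is null.
\item There is an equivalence $I\simeq\colim_wI_w$ over $P$, where $I_w\rightarrow P$ is the realization of a map $\widetilde{I}_w\rightarrow\nu P$ whose source is built from finitely many cells of filtration $1$ and weight at most $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1)~~The group $\pi_t(\nu P)^{t+s}_w$ is built from subquotients of $H^i(\pi_{t+i}C^\bullet_w)$ with $i\geq s$, and these vanish by Lemma \ref{lem:curve}.

(2)~~We construct graded $P$-modules $N^{(w)}\rightarrow E$ whose cofiber is concentrated in weights greater than $w$, starting with $N^{(0)}=P$. Given $N^{(w-1)}\rightarrow E$ with cofiber $L$, let $N^{(w)}$ be the pullback of $E\rightarrow L$ along $P\otimes_EL_w\rightarrow L$. Inductively, $N^{(w-1)}\otimes_PE$ is concentrated in weights less than $w$, and so $L_w\simeq(L\otimes_PE)_w\simeq H_w$. Thus $E\simeq\colim_wN^{(w)}$, and there are cofiber sequences
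\[
N^{(w-1)}\rightarrow N^{(w)}\rightarrow P\otimes_EH_w.
\]
For reasons of weight these split after applying $-\otimes_PE$, hence after applying any $-\otimes_PC^n$. So they are preserved by $\nu$. As $\nu(P\otimes_EH_w)$ is a finite sum of cells of filtration $0$ and weight $w$, we may take $\widetilde{I}_w=\Fib(\nu P\rightarrow\nu N^{(w)})$.
\end{proof}

\subsection{Descendable quotients}

In this subsection, tensor products are over $P$ or $\nu P$. Call an $\bbE_m$ algebra $Q$ in $P$-modules \emph{descendable} if some tensor power of the map $\Fib(P\rightarrow Q)\rightarrow P$ is null. In this case $N\simeq\Tot(N\otimes Q^{\otimes\bullet+1})$ for every $P$-module $N$.

\begin{prop}\label{prop:quotients}
There is a sequence of descendable $\bbE_m$ algebras in $P$-modules, with colimit $Q$, such that the composite $I^{\otimes m+2}\rightarrow P\rightarrow Q$ is null.
\end{prop}
\begin{proof}
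Set $n=m+2$, and let $Q_w$ be the free $\bbE_m$ algebra on the pointed module $P\rightarrow P/I_w^{\otimes n}$. Then $Q=\colim_wQ_w$ receives a map from $P/I^{\otimes n}$ under $P$. It remains to show that $Q_w$ is descendable for each fixed $w$.

The algebra $Q_w$ is the realization of the free $\bbE_m$ algebra $\widetilde{Q}$ on the pointed module $\nu P\rightarrow\nu P/\widetilde{I}_w^{\otimes n}$. The two-step filtration of this pointed module induces an exhaustive increasing filtration of $\widetilde{Q}$, with layers
\[
L_j=\left(\Conf_j(\bbR^m)_+\otimes(\Sigma\widetilde{I}_w^{\otimes n})^{\otimes j}\right)_{\mathrm{h}\Sigma_j},\qquad j\geq0.
\]
The cells of $\Sigma\widetilde{I}_w^{\otimes n}$ have filtration $m+1$ and weight at most $nw$. The space $\Conf_j(\bbR^m)$ is equivalent to a finite free $\Sigma_j$-complex of dimension at most $mj$. So $L_j$ is built from finitely many cells, of filtration at least $(m+1)j-mj=j$ and weight at most $nwj$.

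Let $J=\Fib(\nu P\rightarrow\widetilde{Q})$, which is filtered with layers $\Sigma^{-1}L_j$ for $j\geq1$. Then $J^{\otimes r}$ is a sequential colimit of finite cell complexes. For each of their cells, there is some $j\geq r$ such that the cell has filtration at least $j+1$ and weight at most $nwj$. By \eqref{eq:sublinear}, we may choose $r$ so that $j>a(nwj)$ for all $j\geq r$. Lemma \ref{lem:cells}(1) then shows that the spectrum of maps from each cell to $\nu P$ has vanishing $\pi_0$ and $\pi_1$. The same follows for each of the finite complexes, and so $J^{\otimes r}\rightarrow\nu P$ is null by the Milnor sequence. Applying realization, we find that $Q_w$ is descendable.
\end{proof}

\subsection{Covers}

\begin{defn}
A map $A\rightarrow A'$ of $E$-algebras is a \emph{cover} if for every map $A\rightarrow D$ of $E$-algebras, $\mu$ sends the augmented Amitsur complex of $D\rightarrow D\cotimes_AA'$ to a limit diagram.
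\tqed
\end{defn}

As always for maps of universal descent, covers are closed under base change and composition, and generate a topology for which $\mu$ is a sheaf \cite[Section 3.1]{LZ}. By Lemma \ref{lem:extension}, a filtered colimit of covers of $A$ is a cover of $A$. So covers are also closed under arbitrary tensor products and transfinite composition. As $\mu$ preserves limits, $A\rightarrow A'$ is a cover whenever every $D$ is the limit of its Amitsur complex.

Let $R_0$ be the colimit perfection of the polynomial ring $\pi_0\wP(E)/\frakm$. By Theorem \ref{thm:inputs}(2), there is a map $\wP(E)\rightarrow E(R_0)$ which reduces mod $\frakm$ to the canonical inclusion.

\begin{lemma}\label{lem:covers}
The following maps are covers:
\begin{enumerate}
\item The augmentation $\wP(\Sigma E)\rightarrow E$;
\item The map $\wP(E)\rightarrow E(R_0)$;
\item For $t\in A^\flat$ with image zero in $\pi_0A/\frakm$, the map $A\rightarrow A\cotimes_{E(\kappa[t^{1/p^\infty}])}E$ which sets $t=0$.
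\end{enumerate}
\end{lemma}
\begin{proof}
(1)~~Fix an $E$-algebra $D$ under $\wP(\Sigma E)=L_{K(h)}P$. We must show that $\calG(D)\simeq\Tot\calG(D\otimes_PC^\bullet)$. With $Q$ as in Proposition \ref{prop:quotients}, consider the doubly augmented diagram
\[
\calG(D\otimes_PC^i\otimes_PQ^{\otimes_Pj+1}),\qquad i,j\geq-1,
\]
where $C^{-1}=P$. For each $i\geq-1$ this is a limit diagram in $j$. Indeed, this holds with $Q$ replaced by any descendable algebra, and it passes to sequential colimits by Lemma \ref{lem:extension}. For each $j\geq0$ it is a limit diagram in $i$. Indeed, for any $Q$-module $N$ the map $I^{\otimes_Pm+2}\otimes_PN\rightarrow N$ is null, so that $N\simeq\Tot(N\otimes_PC^\bullet)$. Interchanging the two totalizations gives the claim for $j=-1$.

(2)~~The ring $R_0$ is free over $\pi_0\wP(E)/\frakm$ on the monomials with exponents in $[0,1)$. Lifting this basis exhibits $E(R_0)$ as a completed free $\wP(E)$-module, with $1$ as a basis element. So the map has a module retraction, and every $D$ is the limit of its Amitsur complex.

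(3)~~By Theorem \ref{thm:inputs}(1), $E(\kappa[t^{1/p^\infty}])$ is the localized monoid algebra of $\bbN[1/p]$. So the map is a sequential colimit of maps $A\rightarrow A\otimes_{E[s]}E$, where $E[s]=E[\bbN]$ and $s=t^{1/p^n}$. The limit of the corresponding Amitsur complex of $D$ is the $s$-completion of $D$. This is $D$, because $D$ is $\frakm$-complete and a power of $s$ lies in $\frakm\pi_0D$.
\end{proof}

\begin{lemma}\label{lem:basis}
Every $E$-algebra $A$ has a cover of the form $A\rightarrow E(R)$.
\end{lemma}
\begin{proof}
Base change the first two covers of Lemma \ref{lem:covers} along all elements of $\pi_1A$ and $\pi_0A$ respectively, and tensor the results with each other and with all covers of the third kind. Iterate this $\omega_1$ times to obtain a cover $A\rightarrow A'$, and set $R=(A')^\flat$. Both $\pi_\ast$ and $(-)^\flat$ preserve $\omega_1$-filtered colimits of $E$-algebras. So the three kinds of cover ensure, in turn, that $\pi_1A'=0$, that the counit $\epsilon\colon E(R)\rightarrow A'$ is surjective on $\pi_0$, and that $R\rightarrow\pi_0A'/\frakm$ is injective.

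Thus $\pi_0A'/\frakm\cong R$. By Theorem \ref{thm:inputs}(2), this isomorphism lifts to a $\bbT$-ring map $\pi_0A'\rightarrow\pi_0E(R)$, and this map is a retraction of $\pi_0\epsilon$. So $\epsilon$ is an equivalence.
\end{proof}

\begin{prop}\label{prop:descent}
For every $E$-algebra $A$, the map $\mu(A)\rightarrow\Map(\calF_A,\calF_{E[\bbZ/p]})$ is an equivalence.
\end{prop}
\begin{proof}
Let $\calY$ be the left Kan extension of $\calF_A$ along $E(-)\colon\Perf_\kappa\rightarrow\CAlg_E^\loc$. The counit $\calY\rightarrow\CAlg_E(A,-)$ is an equivalence on every $E(R)$. By Lemma \ref{lem:basis}, it and all its iterated diagonals are locally surjective for the topology generated by covers, so its sheafification is $\infty$-connective. As $\mu$ is a truncated sheaf for this topology,
\[
\mu(A)\simeq\Map(\calY,\mu)\simeq\Map(\calF_A,\mu\circ E(-))=\Map(\calF_A,\calF_{E[\bbZ/p]}).\qedhere
\]
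\end{proof}

\section{Cochains}\label{sec:cochains}

We now apply the preceding two sections to cochain algebras.

\subsection{Proper spaces}

\begin{defn}
A space $X$ is \emph{proper} if each $H_i(X;\bbF_p)$ is finite, and limits of $K(h)$-local spectra over $X$ commute with colimits.
\tqed
\end{defn}

Proper spaces are closed under finite colimits and passage to components, and include $\pi$-finite spaces by Theorem \ref{thm:inputs}(5). So finite complexes are proper, as are Borel constructions on finite $G$-complexes for finite groups $G$.

Fix a pointed connected proper space $X$, and abbreviate $A=E^X$ and $\calF=\calF_A$. For $x\in X$, write $E_x$ for $E$ made into an $A$-algebra by evaluation at $x$. For every $K(h)$-local $A$-module $N$, the map
\begin{equation}\label{eq:basechange}
N\rightarrow\lim_{x\in X}(E_x\cotimes_AN)
\end{equation}
is an equivalence, as both sides preserve colimits in $N$ and it is an equivalence for $N=A$.

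\begin{lemma}\label{lem:connected}
The space $\calF(\kappa)=\CAlg_E(E^X,E)$ is connected.
\end{lemma}
\begin{proof}
Fix $y\colon A\rightarrow E$. Applying \eqref{eq:basechange} to the resulting $A$-module $E$ shows that $E\cotimes_{x,A,y}E\neq0$ for some $x\in X$. By Proposition \ref{prop:unipotent}(2), $y$ lies in the component of $X$.
\end{proof}

\subsection{Artin--Schreier classes}

Evaluation at points gives a map of sheaves $X\rightarrow\calF^\circ$.

\begin{prop}\label{prop:acyclic}
For every sheaf $\calY$ and $i\leq h+1$, the restriction map
\[
H^i(\calF^\circ\times\calY;\bbZ/p)\rightarrow H^i(X\times\calY;\bbZ/p)
\]
is injective.
\end{prop}
\begin{proof}
Fix a map $\Spec R\rightarrow\calF^\circ$, and set $\Phi=X\times_{\calF}\Spec R$. As colimits of sheaves are universal,
\[
\Phi\simeq\colim_{x\in X}\calF_{E_x\cotimes_AE(R)}.
\]
By Proposition \ref{prop:descent} and \eqref{eq:basechange},
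\[
\Map(\Phi,\calF_{E[\bbZ/p]})\simeq\lim_{x\in X}\mu(E_x\cotimes_AE(R))\simeq\mu(E(R))\simeq\Map(\Spec R,\calF_{E[\bbZ/p]}).
\]
By Theorem \ref{thm:inputs}(6) and Lemma \ref{lem:pfinite}, $K(\bbZ/p,h)$ is the subsheaf $\calF^\circ_{E[\bbZ/p]}$ of $\calF_{E[\bbZ/p]}$. As $\Phi\rightarrow\Spec R$ is an effective epimorphism, a map from $\Spec R$ lands in this subsheaf if and only if its restriction to $\Phi$ does. Thus
\[
\Map(\Spec R,K(\bbZ/p,h))\simeq\Map(\Phi,K(\bbZ/p,h)).
\]
Write $f\colon X\times\calY\rightarrow\calF^\circ\times\calY$. We have shown that $f_\ast\bbZ/p=\bbZ/p$ and $R^if_\ast\bbZ/p=0$ for $1\leq i\leq h$. The proposition follows from the Leray spectral sequence.
\end{proof}

For $j\geq1$, a class $c\in H^j(\calF^\circ;\calO)$ induces a homomorphism $c_\ast\colon\pi_j\calF\rightarrow\calO$.

\begin{lemma}\label{lem:artinschreier}
If $1\leq j\leq h$ and $c\in H^j(\calF^\circ;\calO)$ restricts to zero on $X$, then $c_\ast=0$.
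\end{lemma}
\begin{proof}
Consider the class $tc\in H^j(\calF^\circ\times\bbA^1;\calO)$ and the exact sequence
\[
0\rightarrow\bbZ/p\rightarrow\calO\xrightarrow{\varphi-1}\calO\rightarrow0.
\]
The boundary of $tc$ is a class in $H^{j+1}(\calF^\circ\times\bbA^1;\bbZ/p)$ which vanishes on $X\times\bbA^1$, and so is zero by Proposition \ref{prop:acyclic}. Hence $tc=\varphi(b)-b$ for some $b\in H^j(\calF^\circ\times\bbA^1;\calO)$.

An element of $\pi_j(\calF(R))\times R$ determines a map $S^j\times\Spec R\rightarrow\calF^\circ\times\bbA^1$, along which $b$ restricts to an element of $H^j(S^j\times\Spec R;\calO)=R$. This defines a function $\beta$ on the affine scheme $\pi_j\calF\times\bbA^1$, satisfying $\beta^p-\beta=tc_\ast$. Write $\beta=\sum_e\beta_et^e$, a finite sum over $e\in\bbN[1/p]$ whose coefficients are functions on $\pi_j\calF$. Comparing coefficients gives
\[
\beta_{1/p}^p-\beta_1=c_\ast,\qquad\beta_{p^n}=\beta_{p^{n-1}}^p\quad\text{for }n\in\bbZ\setminus\{0\}.
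\]
As the sum is finite, $\beta_{p^n}=0$ for all $n<0$, and hence $\beta_{p^n}=(-c_\ast)^{p^n}$ for all $n\geq0$. Using finiteness again, $c_\ast$ is nilpotent. As $\pi_j\calF$ is reduced, $c_\ast=0$.
\end{proof}

\subsection{The comparison theorem}

Let $\{X_n\}$ be the Bousfield--Kan $\bbF_p$-tower of $X$. Each $X_n$ is connected with homotopy groups finite $p$-groups, and $\colim_nH^\ast(X_n;\bbF_p)\cong H^\ast(X;\bbF_p)$ \cite[Sections I.6, III.6]{BK}. Set $B_n=\tau_{\leq h}X_n$, and let $\calB$ be the limit of this tower in sheaves. The maps $E^{B_n}\rightarrow E^X$ and Lemma \ref{lem:pfinite} provide a factorization
\[
X\rightarrow\calF^\circ\xrightarrow{q}\calB
\]
of the canonical map. By Lemma \ref{lem:connected}, on $\kappa$-points $q$ is a map
\begin{equation}\label{eq:comparison}
\CAlg_E(E^X,E)\rightarrow\lim_nB_n\simeq\tau_{\leq h}X_p^\wedge
\end{equation}
under $X$. It does not depend on the basepoint. As $E_0$ has no nontrivial idempotents, both sides preserve finite disjoint unions, so \eqref{eq:comparison} is defined and natural for all proper spaces.

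\begin{theorem}\label{thm:main}
Let $X$ be a proper space, such as a finite complex.
\begin{enumerate}
\item The map \eqref{eq:comparison} induces an equivalence $\tau_{\leq h}\CAlg_E(E^X,E)\simeq\tau_{\leq h}X_p^\wedge$.
\item If $Y$ is a complex of dimension at most $h$, then $\pi_0\CAlg_E(E^X,E^Y)\cong[Y,X_p^\wedge]$.
\item If in addition $X$ and $Y$ are nilpotent, then taking cochains gives a bijection $[Y_p^\wedge,X_p^\wedge]\rightarrow\pi_0\CAlg_E(E^X,E^Y)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1)~~We may suppose that $X$ is pointed and connected. Let $\Psi$ be the fiber of $q$, which is unipotent by Lemma \ref{lem:closure}. It is sufficient to show that the sheaf $\Psi$ is $h$-connected. For then $\pi_i\calF\cong\pi_i\calB$ for $1\leq i\leq h$, and we may pass to $\kappa$-points.

By Lemma \ref{lem:continuity}, the map
\begin{equation}\label{eq:cohomology}
H^i(\calB;\calO)\rightarrow H^i(X;\calO)=H^i(X;\kappa)
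\end{equation}
is bijective for $i\leq h$ and injective for $i=h+1$. Suppose the image of $\pi_1\calF$ were a proper closed subgroup of the pro-$p$ group $\pi_1\calB$. Then some nonzero homomorphism $\pi_1\calB\rightarrow\bbZ/p\subset\calO$ would vanish on it, contradicting the injectivity of \eqref{eq:cohomology} for $i=1$. So $\Psi$ is connected.

Suppose for contradiction that the first nontrivial homotopy sheaf of $\Psi$ is $U=\pi_j\Psi$, with $1\leq j\leq h$. The group $\pi_1\calF$ acts on $U$, and we claim that there is a nonzero invariant homomorphism $\chi\colon U\rightarrow\calO$. Indeed, the unipotent group scheme $U\rtimes\pi_1\calF$ has a quotient $G$ of finite type in which $U$ has nontrivial image $\overline{U}$. As $G$ is nilpotent, $\overline{U}/[G,\overline{U}]$ is nontrivial, and so has a nonzero homomorphism to the additive group.

By the Hurewicz theorem, $q_\ast\calO=\calO$ and $R^iq_\ast\calO=0$ for $0<i<j$, and the global sections of $R^jq_\ast\calO$ are the invariant homomorphisms $U\rightarrow\calO$. So there is an exact sequence
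\[
H^j(\calF^\circ;\calO)\rightarrow H^0(\calB;R^jq_\ast\calO)\rightarrow H^{j+1}(\calB;\calO)\rightarrow H^{j+1}(\calF^\circ;\calO).
\]
The last map is injective, since \eqref{eq:cohomology} is. Hence $\chi$ is the image of some $c\in H^j(\calF^\circ;\calO)$, which means that $\chi$ is the composite of $U\rightarrow\pi_j\calF$ with $c_\ast$. As \eqref{eq:cohomology} is surjective for $i=j$, we may subtract a class pulled back from $\calB$ to arrange that $c$ vanishes on $X$, and this does not change $\chi$. Now Lemma \ref{lem:artinschreier} gives $\chi=0$, a contradiction.

(2)~~We have $\CAlg_E(E^X,E^Y)\simeq\Map(Y,\CAlg_E(E^X,E))$, and $[Y,Z]\cong[Y,\tau_{\leq h}Z]$ for every space $Z$.

(3)~~The maps $X\rightarrow X_p^\wedge$ and $Y\rightarrow Y_p^\wedge$ are mod $p$ homology equivalences. So they induce equivalences on $E$-cochains, and $[Y_p^\wedge,X_p^\wedge]\cong[Y,X_p^\wedge]$. By naturality, the composite of the evaluation map $X_p^\wedge\rightarrow\CAlg_E(E^X,E)$ with \eqref{eq:comparison} is the truncation map. So the inverse of the bijection in (2) is given by taking cochains.
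\end{proof}

\begin{ex}
(1)~~If $X$ is a connected finite complex, then at every height $\pi_1\CAlg_E(E^X,E)$ is the pro-$p$ completion of $\pi_1X$.

(2)~~For $n\geq1$ and $1\leq i\leq h$, there is an isomorphism $\pi_0\CAlg_E(E^{S^n},E^{S^i})\cong\pi_iS^n\otimes\bbZ_p$.

(3)~~If $G$ is any finite group, then $\CAlg_E(E^{BG},E)$ has the $h$-type of $BG_p^\wedge$. For the case of $p$-groups at height $1$, compare \cite[Section 6.5]{Bal}.
\tqed
\end{ex}

\begin{rmk}
Over a finite field one recovers the free loop space, as happens for $\bbF_p$-cochains \cite{Man}. Let $E'$ be a Lubin--Tate spectrum over a finite field with algebraic closure $\kappa$, so that $E'\simeq E^{\mathrm{h}\bbZ}$ for the action of Frobenius. For proper $X$, we have
\[
\CAlg_{E'}((E')^X,E')\simeq\CAlg_E(E^X,E)^{\mathrm{h}\bbZ}.
\]
The map \eqref{eq:comparison} is equivariant for the trivial action on its target, and has $h$-connected fibers. So $\CAlg_{E'}((E')^X,E')$ has the $(h-1)$-type of $\Map(S^1,X_p^\wedge)$.
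\tqed
\end{rmk}

\subsection{Exotic maps}

Among proper spaces, $K(\bbZ/p,h+1)$ shows that geometric classes can be lost in degree $h+1$. We end by showing that new classes can also appear in this degree, and for finite complexes.

We use two results of Ravenel--Wilson \cite{RW}; see \cite[Appendix]{JW}, \cite{Mit}, and \cite[Section 2]{HL} for treatments including $p=2$. Let $K$ be an associative algebra in $E$-modules with $K_\ast=E_\ast/\frakm$. First, the Pontryagin ring $K_\ast K(\bbZ/p,h)$ is generated by the image of $K_\ast((B\bbZ/p)^{\times h})$ under the cup product map. Second, the Conner--Floyd conjecture holds: the bottom class in the reduced $BP$-homology of $(B\bbZ/p)^{\wedge h}$ has annihilator $(p,v_1,\ldots,v_{h-1})$. This class generates a subcomodule, so by Landweber exactness it is also nonzero in uncompleted $E$-homology.

\begin{theorem}\label{thm:sharp}
Let $Z$ be a sufficiently large finite skeleton of $(B\bbZ/p)^{\wedge h}$, and set $X=\Sigma Z$. Then $X$ is $h$-connected with $\pi_{h+1}X\cong\bbZ/p$, but there is a surjective homomorphism
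\[
\pi_0\CAlg_E(E^X,E^{S^{h+1}})\cong\pi_{h+1}\CAlg_E(E^X,E)\rightarrow\kappa.
\]
\end{theorem}
\begin{proof}
Let $g_0\in E^0K(\bbZ/p,h)$ correspond to the generator of $\bbZ/p$ under Theorem \ref{thm:inputs}(6). Then $g_0$ is the composite $K(\bbZ/p,h)\simeq\mu(E)\rightarrow\GL_1E$. This is an $H$-map, since the $H$-space structure on $K(\bbZ/p,h)$ is unique, and $g_0\not\equiv1$ mod $\frakm$. So $g_0$ defines a nontrivial character of the Pontryagin ring $K_\ast K(\bbZ/p,h)$, and hence its image in $K^0((B\bbZ/p)^{\wedge h})$ is not $1$. Take $Z$ of dimension greater than $h$, and large enough that $g_0|_Z\neq1$ in $K^0Z$.

By the proof of Theorem \ref{thm:main}, the sheaf $\calF^\circ$ is $h$-connected. Set $U=\pi_{h+1}\calF$. A generator of $\pi_{h+1}X$ has nonzero $E$-Hurewicz image, so the induced map $E^X\rightarrow E^{S^{h+1}}$ is nonzero on reduced cochains. Thus $U\neq0$.

We claim that $\Hom(U,\bbZ/p)=H^{h+1}(\calF^\circ;\bbZ/p)$ vanishes. If not, then by Proposition \ref{prop:acyclic} the fundamental class of $X$ extends to a pointed map $\calF^\circ\rightarrow K(\bbZ/p,h+1)$. Let $D=E\cotimes_AE$ be the bar construction on $A=E^X$, with coproduct $\Delta$. Looping gives an $H$-map
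\[
\calF_D\simeq\Omega\calF\rightarrow K(\bbZ/p,h)\rightarrow\calF_{E[\bbZ/p]}.
\]
By Proposition \ref{prop:descent}, applied to $D$ and to $D\cotimes_ED$, this comes from a point of $\mu(D)$ whose underlying unit $g\in\pi_0D$ satisfies $\Delta(g)=g\otimes g$. The map $Z\rightarrow\Omega X\rightarrow\calF_D$ corresponds to a map of algebras $D\rightarrow E^Z$, and by construction this sends $g$ to $g_0|_Z$.

On the other hand, the bar filtration of $D$ induces an exhaustive increasing coalgebra filtration of $\pi_\ast(K\otimes_ED)$ whose bottom term is $K_\ast$. The only grouplike element of such a coalgebra is $1$. So $g$ has image $1$ in $\pi_0(K\otimes_ED)$, and therefore in $\pi_0(K\otimes_EE^Z)=K^0Z$. This contradicts the choice of $Z$, proving the claim.

Finally, choose a nonzero homomorphism $U\rightarrow\calO$. Its image is a reduced closed subgroup, so is either finite or all of $\calO$. The claim excludes the first case. Hence $U(\kappa)\rightarrow\kappa$ is surjective, and Proposition \ref{prop:unipotent} completes the proof.
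\end{proof}

\end{document}
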